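\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Every folding orbit of a polygon with general side lengths is dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that folding acts minimally, uniquely ergodically and with a spectral gap on the
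congruence classes of plane $n$-gons with general side lengths, for every $n\geq 5$.
For general pentagons the associated complex K3 surface has no finite orbit.
The proofs use elliptic fibrations and the torsion values of their sections.
\end{abstract}
\maketitle

\section{Introduction}

Let $\ell=(\ell_1,\dots,\ell_n)$ be a vector of positive real numbers and let $M_\ell$ be the
space of closed plane polygons with these side lengths, up to orientation preserving isometries.
Self-intersections are allowed. A \textit{folding} reflects one vertex in the line through its
two neighbors. For general $\ell$ the space $M_\ell$ is a compact manifold of dimension $n-3$, and
the $n$ foldings $\sigma_1,\dots,\sigma_n$ are real analytic involutions which preserve a natural
probability measure $\vol$. We denote the group they generate by
\[\Gamma=\langle\sigma_1,\dots,\sigma_n\rangle.\]

The case $n=4$ goes back to Darboux \cite{Darboux}. Here $M_\ell$ is the real locus of a curve of
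genus one, and the product of two adjacent foldings is a translation. This dynamical system was
studied further by Esch and Rogers \cite{EschRogers} and by Benoist and Hulin \cite{BenoistHulin}.
The orbits are finite when the translation is torsion, and this happens on infinitely many
hypersurfaces in the space of side lengths.

For $n=5$ the space $M_\ell$ is the real locus of a K3 surface on which $\Gamma$ acts by
automorphisms. It is one of the basic examples in the work of Cantat and Dujardin
\cite{CDrandom,CDoutlook}, who prove ergodicity and classify stationary measures. Such a
classification determines the fate of a \textit{given} pentagon only if one knows that its orbit
is infinite. In \cite{CDfinite} they show that a very general Wehler surface has no finite orbit,
but the analogous problem for pentagons is left open. For $n\geq6$ the theory of surface
automorphisms no longer applies to $M_\ell$, and we know of no description of the orbit closures or
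of the invariant measures. In this article we solve these problems for general side lengths and
all $n\geq5$.

\begin{theorem}\label{thm:main}
For each $n\geq5$ there is a non-zero real polynomial $R_n$ in $n$ variables such that the
following statements hold whenever $R_n(\ell)\neq0$ and $M_\ell\neq\emptyset$.
\begin{enumerate}
\item The closure of every $\Gamma$-orbit is a union of connected components of $M_\ell$.
\item Every $\Gamma$-invariant probability measure is a constant multiple of $\vol$ on each
connected component.
\item There is an $\varepsilon>0$ such that $\max_j\|f\circ\sigma_j-f\|_2\geq\varepsilon\|f\|_2$
for all $f\in L^2(M_\ell,\vol)$ with integral zero on each connected component.
\end{enumerate}
They also hold whenever $\ell_1,\dots,\ell_n$ are algebraically independent over $\QQ$.
\end{theorem}

If $M_\ell$ is disconnected, then it has two components and they are mirror images of each other
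\cite{KapovichMillson}. Thus (1) and (2) say that $\Gamma$ acts minimally and uniquely ergodically
on the space $\overline M_\ell$ of congruence classes. Some condition on $\ell$ is necessary, see
Remark \ref{rem:dixon}. Our proof does not produce $R_n$ explicitly.

For $a\in(\CC^*)^5$ the complex pentagons with squared side lengths $a_j$ form the surface
\[X_a^\circ=\Bigl\{(z_1:\dots:z_5)\in\PP^4 \Bigm| z_1\cdots z_5\neq0,\ \sum z_j=0,\
\sum a_j/z_j=0\Bigr\}.\]
For general $a$ its closure is a Hessian quartic with ten nodes. Its minimal resolution $X_a$ is
the K3 surface mentioned above.

\begin{theorem}\label{thm:K3}
For all $a$ in a non-empty Zariski open subset of $(\CC^*)^5$, the group $\Gamma$ has no finite
orbit on $X_a(\CC)$. If $a_1,\dots,a_5$ are algebraically independent, then every orbit is Zariski
dense.
\end{theorem}

\begin{corollary}
Let $n=5$ and let $\ell$ lie outside a suitable hypersurface. Start from an arbitrary pentagon and
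fold it repeatedly at independent, uniformly chosen vertices. Then almost surely the resulting
sequence is equidistributed in $\overline M_\ell$ with respect to $\vol$.
\end{corollary}
\begin{proof}
Almost surely every limit of the empirical measures is stationary \cite{Breiman}. Cantat and
Dujardin \cite{CDrandom} prove the following for a finitely supported random walk by real
automorphisms of a real projective K3 surface: an ergodic stationary measure on the real locus is
invariant, or it is supported on a proper invariant subvariety. Theorem \ref{thm:main} (1) excludes
the second case, and (2) identifies the limit.
\end{proof}

\noindent\textbf{Question:} Does the corollary remain true for $n\geq6$?

\subsection{Outline}
Section \ref{sec:prelim} recalls polygon spaces and the relative Manin--Mumford theorem.
In Section \ref{sec:fibration} we describe the product of two adjacent foldings as a translation
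on an elliptic fibration. Section \ref{sec:dense} shows that the conclusions of Theorem
\ref{thm:main} hold as soon as every orbit meets a fiber on which such a translation has infinite
order. The passage from twists to flows used there is familiar from the work of Goldman
\cite{Goldman} and Previte--Xia \cite{PreviteXia} on character varieties and of Cantat
\cite{Cantat} on K3 surfaces. The main step is in Section \ref{sec:free}. The torsion values of a
twist depend on three side lengths only, and for algebraically independent lengths this is
incompatible with the closing up of the polygon. We then specialise by means of the relative
Manin--Mumford theorem; its relevance to finite orbits was pointed out by Corvaja, Tsimerman and
Zannier \cite{CTZ}. Theorem \ref{thm:K3} is proved in Section \ref{sec:K3}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $n\geq5$ and indices are read modulo $n$. For a subfield $k\subset\CC$ we write
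$\overline k$ for its algebraic closure in $\CC$.

\subsection{Polygon spaces}
A polygon is given by its edge vectors $z_j=\ell_je^{i\theta_j}\in\CC$ with $z_1+\dots+z_n=0$. We
set $a_j=\ell_j^2$ and $u\wedge v=\Im(\bar uv)$, and we assume that
\begin{equation}\label{eqn:generic}
\sum_j\epsilon_j\ell_j\neq0\qquad\text{for all non-zero }\epsilon\in\{-1,0,1\}^n.
\end{equation}
Then the $\ell_j$ are distinct, so that $z_j+z_{j+1}\neq0$. Moreover no polygon lies on a line, so
$0$ is a regular value of the function $S=\sum z_j$ on the torus with coordinates $\theta_j$. The
manifold $M=M_\ell$ is the quotient of $S^{-1}(0)$ by rotations, and $\vol$ is the normalised
measure induced by
\[|d\theta_1\wedge\dots\wedge d\theta_n|\,/\,|d\Re S\wedge d\Im S|.\]

Call the $j$-th vertex \textit{flat} if $z_j\wedge z_{j+1}=0$. Merging the two edges at a flat
vertex gives an $(n-1)$-gon whose lengths satisfy \eqref{eqn:generic} again. Hence the polygons
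with at least one, respectively two, flat vertices form a finite union of closed submanifolds of
codimension one, respectively two. In particular the open set $O\subset M$ of polygons with at
most one flat vertex meets each component of $M$ in a dense connected set.

\subsection{Foldings and twists}
With $w_j=a_j/z_j=\bar z_j$, the folding $\sigma_j$ is given by
\begin{equation}\label{eqn:fold}
(z_j,z_{j+1})\longmapsto\frac{z_j+z_{j+1}}{w_j+w_{j+1}}\,(w_j,w_{j+1}),
\end{equation}
the other edges being fixed. For arbitrary $a_j,z_j\in\CC^*$ the same formula defines a birational
involution which preserves $z_j+z_{j+1}$ and $w_j+w_{j+1}$. We call $g_j=\sigma_j\sigma_{j+1}$ a
\textit{twist}. It preserves the squared diagonal
\[D_j=(z_j+z_{j+1}+z_{j+2})(w_j+w_{j+1}+w_{j+2}).\]
Consider also the vector field
\[\xi_j=(z_{j+1}\wedge z_{j+2})\,\partial_{\theta_j}+(z_{j+2}\wedge z_j)\,\partial_{\theta_{j+1}}
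+(z_j\wedge z_{j+1})\,\partial_{\theta_{j+2}}.\]
Its flow preserves $S_j=z_j+z_{j+1}+z_{j+2}$ and commutes with rotations, so it acts on $M$.

\begin{lemma}\label{lem:fields}
\begin{enumerate}
\item[(a)] The foldings and the flows preserve $\vol$, and $g_j$ commutes with the flow of $\xi_j$.
\item[(b)] The $\xi_j$ span the tangent space at every point of $O$.
\item[(c)] Each $D_j$ is non-constant on each component of $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $s=z_j+z_{j+1}$ we have
$d\Re s\wedge d\Im s=(z_j\wedge z_{j+1})\,d\theta_j\wedge d\theta_{j+1}$. The folding $\sigma_j$
fixes $s$ and changes the sign of $z_j\wedge z_{j+1}$. Hence it changes the sign of
$d\theta_j\wedge d\theta_{j+1}$ and preserves $\vol$. The contraction of
$d\theta_j\wedge d\theta_{j+1}\wedge d\theta_{j+2}$ with $\xi_j$ is $d\Re S_j\wedge d\Im S_j$. So
$\xi_j$ is divergence free, and both $\sigma_j$ and $\sigma_{j+1}$ send it to $-\xi_j$.

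(b) We may assume that $z_j\wedge z_{j+1}\neq0$ for $1\leq j<n$. Then $\xi_1,\dots,\xi_{n-2}$ are
in echelon form, and $S^{-1}(0)$ has dimension $n-2$.

(c) Near a polygon without flat vertices, the flow of $\xi_{j-2}$ turns $z_j$ and fixes the
non-zero vector $z_{j+1}+z_{j+2}$.
\end{proof}

\subsection{Torsion values of sections}
We need the following case of the relative Manin--Mumford theorem of Gao and Habegger.

\begin{theorem}[\cite{GaoHabegger}]\label{thm:RMM}
Let $\mathcal A\to V$ be an abelian scheme of relative dimension $g$ over a smooth irreducible
quasi-projective complex variety. Let $P$ be a section whose multiples are Zariski dense in
$\mathcal A$. If $\dim V<g$, then the points $v\in V$ for which $P(v)$ is torsion are not Zariski
dense in $V$.
\end{theorem}

\section{The elliptic fibration of a twist}\label{sec:fibration}
This section contains Darboux's description of a twist in the form we need. We first consider
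three edges $z_1,z_2,z_3$ only, without a closing condition, and write $g=g_1$ and $D=D_1$.

\subsection{The pencil of cubics}
\begin{lemma}\label{lem:infinite}
If $\ell_1\neq\ell_2\neq\ell_3$, then $g$ has infinite order, even modulo rotations.
\end{lemma}
\begin{proof}
The points $(z_1,z_2,z_3)=(\lambda_1,\lambda_2,\lambda_3)$ with $\lambda_j=\pm\ell_j$ are fixed.
Near such a point write $z_j=\lambda_je^{i\theta_j}$ and put $x=\theta_1-\theta_2$,
$y=\theta_2-\theta_3$ and $c_j=\lambda_j/(\lambda_j+\lambda_2)$ for $j=1,3$. The derivatives of
$\sigma_1$ and $\sigma_2$ are
\[(x,y)\mapsto(-x,\,y+2c_1x)\qquad\text{and}\qquad(x,y)\mapsto(x+2c_3y,\,-y).\]
Their product has trace $4c_1c_3-2$. If $\ell_2$ is the smallest of the three lengths, we can
choose the signs so that $c_1,c_3>1$. Otherwise we can choose them so that $c_1c_3<0$. In both cases
the trace lies outside $[-2,2]$.
\end{proof}

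For $a\in(\CC^*)^3$ the level sets of $D$ in $\PP^2$ are the cubics
\[E_{a,D}\colon\quad(z_1+z_2+z_3)(a_1z_2z_3+a_2z_1z_3+a_3z_1z_2)=D\,z_1z_2z_3 .\]
The base points of this pencil are the permutations of $(1:0:0)$ and of $(0:1:-1)$. A general member
is smooth at these points, hence everywhere by Bertini's theorem. The member $D=\infty$ is a
triangle, so the $j$-invariant is a non-constant function of $D$. We take $(1:0:0)$ as the origin.

By Lemma \ref{lem:infinite}, $g$ induces an automorphism of infinite order of the generic member
over $\QQ(a_1,a_2,a_3,D)$. It is therefore the translation by a non-torsion point $P$. We fix a
non-empty Zariski open set $U\subset(\CC^*)^3\times\CC^*$, defined over $\QQ$, such that for all
$(a,D)\in U$
\begin{itemize}
\item $E_{a,D}$ is smooth, $P(a,D)$ is defined, and $D\neq(\sqrt{a_1}\pm\sqrt{a_2}\pm\sqrt{a_3})^2$;
\item on a dense open subset of $E_{a,D}$ the formulas for $g$ are regular, have non-zero
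coordinates, and agree with the translation by $P(a,D)$.
\end{itemize}

\begin{definition}
A pair $(a,D)$ is \textit{free} if it lies in $U$ and $P(a,D)$ is not torsion. For given side
lengths, $\Sigma_j$ denotes the set of $D\in\CC$ such that $(a_j,a_{j+1},a_{j+2},D)$ is not free, and
\[N_j=\{z\in M\mid D_j(z)\notin\Sigma_j\}.\]
We call $\ell$ \textit{admissible} if it satisfies \eqref{eqn:generic} and each of the lines
$\{(a_j,a_{j+1},a_{j+2})\}\times\CC$ meets $U$.
\end{definition}

Admissibility is a non-empty Zariski open condition on $(a_1,\dots,a_n)$, defined over $\QQ$. If
$\ell$ is admissible, then $P$ is not torsion along any of these lines by Lemma \ref{lem:infinite},
so $\Sigma_j$ is countable. Since $U$ and $P$ are defined over $\QQ$, we also have
\begin{equation}\label{eqn:algebraic}
\Sigma_j\subset\overline{\QQ(a_j,a_{j+1},a_{j+2})}
\qquad\text{if $a_j,a_{j+1},a_{j+2}$ are algebraically independent.}
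\end{equation}

\subsection{The real fibers}
Let $\ell$ be admissible and let $z$ be a polygon with $(a_j,a_{j+1},a_{j+2},D_j(z))\in U$. Keep all
edges other than $z_j,z_{j+1},z_{j+2}$ fixed. On the resulting set of polygons these three edges
are never all parallel. So this set is a finite union of periodic orbits of $\xi_j$, which we call
\textit{$j$-circles}. By Lemma \ref{lem:fields} (a), a power $g_j^N$ acts on each of them as a
rotation in the time parameter of the flow.

\begin{lemma}\label{lem:rotation}
\begin{enumerate}
\item[(a)] On a $j$-circle in $N_j$ this rotation is irrational.
\item[(b)] In a continuous family of $j$-circles parametrised by an interval $I$ of values of $D_j$,
the rotation number $\rho$ of $g_j^N$ is not constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $S_j$ is fixed and non-zero, $(z_j:z_{j+1}:z_{j+2})$ embeds the circle in the cubic. By
continuity $g_j^N$ acts on all of it as the translation by $NP$. This proves (a).

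Suppose that $\rho$ is constant on $I$. It is irrational by (a). So each circle is the closure of
an orbit of a translation, hence a coset of a circle subgroup. Let $\omega(D)$ be the period of the
cubic along the circle. Then $NP(D)=\rho\,\omega(D)$ modulo periods for all $D\in I$. This identity
of holomorphic sections persists under analytic continuation in $D$. As $P$ is single valued,
$\rho(\omega'-\omega)$ is a period for every image $\omega'$ of $\omega$ under monodromy, and so
$\omega'=\omega$. But the monodromy group of an elliptic surface with non-constant $j$-invariant has
finite index in $\mathrm{SL}_2(\ZZ)$ and fixes no non-zero vector.
\end{proof}

\section{Construction of dense orbits}\label{sec:dense}
The goal of this section is the following criterion.

\begin{proposition}\label{prop:criterion}
Let $\ell$ be admissible and suppose that every $\Gamma$-orbit meets $N_1\cup\dots\cup N_n$. Then
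the statements (1), (2) and (3) of Theorem \ref{thm:main} hold.
\end{proposition}

\subsection{From one twist to all twists}
For a set $J$ of indices put
\[A_J=\{z\in M\mid D_j(z)\notin\Sigma_j\cup\{a_{j+3}\}\text{ for all }j\in J\},\]
and let $A=A_{\{1,\dots,n\}}$. By Lemma \ref{lem:fields} (c) the set $A$ has full volume.

\begin{lemma}\label{lem:propagate}
Let $C\subset N_j$ be a $j$-circle.
\begin{enumerate}
\item[(a)] All but countably many points of $C$ lie in $A_{\{j+2\}}$.
\item[(b)] If $j\in J$ and $C$ meets $A_J$, then all but countably many points of $C$ lie in
$A_{J\cup\{j+1\}}$.
\item[(c)] The $(j-1)$-st vertex is flat at only finitely many points of $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
An analytic function on $C$ is constant or has finite fibers. If $z_j$ were constant on $C$, then so
would be the non-zero vector $z_{j+1}+z_{j+2}$, and $C$ would have at most two points. Thus $z_j$ is
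not constant, and neither is $z_{j+2}$. As $z_{j-1}$ is constant, (c) follows. The vector
$b=z_{j+3}+z_{j+4}$ is non-zero, and it is constant because $n\geq5$. So $D_{j+2}=|z_{j+2}+b|^2$ is
not constant, which gives (a).

In (b) the constant vector $b'=S_j+z_{j+3}$ is non-zero because $D_j\neq a_{j+3}$. Hence
$D_{j+1}=|b'-z_j|^2$ is not constant. Each $D_k$ with $k\in J$ is either non-constant on $C$ or
constant with a permitted value.
\end{proof}

\subsection{Closed invariant sets}
\begin{proof}[Proof of Proposition \ref{prop:criterion} (1)]
Let $K\subset M$ be closed, invariant and non-empty. By Lemma \ref{lem:rotation} (a) it contains
the $j$-circle through each point of $K\cap N_j$. By assumption $K$ meets some $N_j$. Applying
Lemma \ref{lem:propagate} (a) once and (b) repeatedly, we see that $K$ meets $A$.

By Lemma \ref{lem:propagate} (b) the closure $K'$ of $K\cap A$ is invariant under all the flows. By
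(c) a flat vertex can be removed by an arbitrarily small motion within $K\cap A$. Hence $K'$ meets
$O$. The flows act transitively on each component of $O$ by Lemma \ref{lem:fields} (b), so $K$
contains a component of $M$.

Now remove from $K$ all components of $M$ which it contains. What remains is closed and invariant
and contains no component. So it is empty.
\end{proof}

\subsection{Invariant measures}
\begin{proof}[Proof of Proposition \ref{prop:criterion} (2)]
Let $\mu$ be a non-zero finite invariant measure. On $N_j$ the Birkhoff averages of a continuous
function under $g_j$ converge pointwise. The limit is its mean over a finite union of $j$-circles,
and this mean does not change if the function is composed with the flow of $\xi_j$. Hence
$\mu|_{N_j}$ is invariant under this flow. By Fubini's theorem it vanishes on every Borel set which
meets each $j$-circle in a countable set.

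The countably many sets $\gamma N_j$ with $\gamma\in\Gamma$ cover $M$, so $\mu(N_j)>0$ for some $j$.
Lemma \ref{lem:propagate} (a) and (b) then give $\mu(A)>0$. By (b), for every $k$ the set $A$ differs
by a $\mu$-null set from the union of the $k$-circles which meet it. So $\mu|_A$ is invariant under
all the flows, and by (c) it is carried by $O$. Write $\mu|_A=h\cdot\vol$ with a distribution $h$.
Lemma \ref{lem:fields} gives $\xi_kh=0$ for all $k$, and hence $dh=0$ on $O$. Thus $\mu|_A$ is
non-zero and is a constant multiple of $\vol$ on each component of $M$.

The part of $\mu$ which is singular with respect to $\vol$ is invariant too. By what we have just
shown it must vanish. As $A$ has full volume, we conclude that $\mu=\mu|_A$.
\end{proof}

\subsection{The spectral gap}
We use the action on the cotangent bundle. For the general relation between this action and
spectral gaps see DeWitt and Dolgopyat \cite{DeWittDolgopyat}.

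\begin{proof}[Proof of Proposition \ref{prop:criterion} (3)]
Otherwise there are unit vectors $f_m\in L^2(M)$ with integral zero on each component such that
$\|f_m\circ\sigma_j-f_m\|_2\to0$ for all $j$. A weak limit is invariant, hence locally constant by
(2), hence zero. After passing to a subsequence there is therefore a microlocal defect measure
\cite{Gerard}. This is a probability measure $\nu$ on the cosphere bundle $S^*M$ such that
$\langle Tf_m,f_m\rangle$ tends to the $\nu$-integral of the principal symbol of $T$, for every
classical pseudodifferential operator $T$ of order zero. Conjugating $T$ by the foldings shows that
$\nu$ is $\Gamma$-invariant. By (2) its image in $M$ is absolutely continuous.

Fix $j$. Near a $j$-circle there are analytic coordinates $(\varphi,y)$ with $\varphi\in\RR/\ZZ$ in
which $\xi_j$ is a multiple of $\partial_\varphi$ and
\[g_j^N(\varphi,y)=(\varphi+\rho(y),y).\]
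By Lemmas \ref{lem:fields} (c) and \ref{lem:rotation} (b) we have $d\rho\neq0$ almost everywhere.
The $k$-th iterate pulls the covector $p\,d\varphi+q\,dy$ back to $p\,d\varphi+q\,dy+kp\,d\rho$. Its
direction is not recurrent if $p\,d\rho\neq0$. By Poincar\'e's recurrence theorem, $\nu$-almost every
covector annihilates $\xi_j$. This holds for all $j$ and contradicts Lemma \ref{lem:fields} (b).
\end{proof}

\section{Construction of a twist of infinite order}\label{sec:free}
It remains to verify the hypothesis of Proposition \ref{prop:criterion}.

\subsection{Algebraically independent side lengths}
\begin{proposition}\label{prop:independent}
If $\ell_1,\dots,\ell_n$ are algebraically independent, then every $\Gamma$-orbit meets
$N_1\cup\dots\cup N_n$.
\end{proposition}
\begin{proof}
Suppose that the orbit of $z$ does not. By \eqref{eqn:algebraic}, $D_j$ is algebraic over
$\QQ(\ell_j,\ell_{j+1},\ell_{j+2})$ for every $j$ and at every point of the orbit. Put
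$u_j=z_{j+1}/z_j$. Then at every point of the orbit
\begin{equation}\label{eqn:neighbors}
\overline{\QQ(\ell_j,\ell_{j+1},\ell_{j+2},u_j)}=\overline{\QQ(\ell_j,\ell_{j+1},\ell_{j+2},u_{j+1})}.
\end{equation}
Indeed, rotate the polygon so that $z_{j+1}=\ell_{j+1}$. Then $b=z_j+z_{j+1}\neq0$ and $\bar b$ lie
in the field on the left, and $D_j=(b+z_{j+2})(\bar b+a_{j+2}/z_{j+2})$ is a non-trivial quadratic
equation for $z_{j+2}$. The other inclusion is symmetric.

\smallskip\noindent
\textit{Step 1: $u_2$ is transcendental over $\QQ(\ell_1,\dots,\ell_4)$.}
Otherwise \eqref{eqn:neighbors} for $j=1,\dots,n-3$ shows that $u_1,\dots,u_{n-2}$ are algebraic over
$\QQ(\ell_1,\dots,\ell_{n-1})$. Then so is $\ell_n=|z_1+\dots+z_{n-1}|$, a contradiction.

\smallskip\noindent
\textit{Step 2: $z_1+z_2$ is perpendicular to $z_2+z_3$.}
Put $k=\overline{\QQ(\ell_2,\ell_3)}$ and $F=\overline{k(u_2)}$. By Step 1, $\ell_1$ and $\ell_4$ are
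algebraically independent over $F$. Rotate $z$ so that $r=z_1+z_2$ is real and positive. The folding
$\sigma_1$ replaces $z_2$ by $\bar z_2$. So it fixes $u_3$ and replaces $u_2$ by
\[u_2'=u_2z_2^2/a_2.\]
We locate $u_2'$ in two ways. On the one hand it is a rational function of $a_1,a_2,u_1,u_2$ by
\eqref{eqn:fold}, so it lies in $\overline{F(\ell_1)}$ by \eqref{eqn:neighbors} with $j=1$. On the
other hand \eqref{eqn:neighbors} with $j=2$, applied first to $z$ and then to $\sigma_1z$, shows that
$u_3$ and $u_2'$ lie in $\overline{F(\ell_4)}$. Hence
\[u_2'\in\overline{F(\ell_1)}\cap\overline{F(\ell_4)}=F.\]
It follows that $z_2$, $z_3$ and their real parts $x_2$, $x_3$ lie in $F$. We have
\begin{equation}\label{eqn:cosine}
a_1=r^2-2x_2r+a_2,\qquad D_1=r^2+2x_3r+a_3.
\end{equation}
Thus $r$ lies in $\overline{F(\ell_1)}$ and is transcendental over $F$.

Let $\delta$ be the derivation of $\overline{F(\ell_1)}$ which vanishes on $k(\ell_1)$ and satisfies
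$\delta u_2=1$. It preserves $F$, its constants in $F$ are the elements of $k$, and
$\delta a_1=\delta D_1=0$. From \eqref{eqn:cosine} we get $(r-x_2)\,\delta r=r\,\delta x_2$ and
$(r+x_3)\,\delta r=-r\,\delta x_3$, and therefore
\[(r+x_3)\,\delta x_2+(r-x_2)\,\delta x_3=0.\]
Since $r\notin F$, this means that $\delta x_3=-\delta x_2$ and $(x_2+x_3)\,\delta x_2=0$. If
$\delta x_2=0$, then $x_2,x_3\in k$ and so $u_2\in k$, contrary to Step 1. Hence $x_2+x_3=0$, as
claimed.

\smallskip\noindent
\textit{Step 3.} Let $v_j$ be the vertices, so that $z_j=v_j-v_{j-1}$. By Step 2 and cyclic symmetry
each of the non-zero vectors $v_{j+1}-v_{j-1}$ is perpendicular to the next one. This is impossible
if $n$ is odd. If $n$ is even, then the even vertices lie on a line and the odd ones on a
perpendicular line. Take the intersection of these lines as the origin. Then
$a_j=|v_{j-1}|^2+|v_j|^2$, and so $\sum(-1)^ja_j=0$. This contradicts algebraic independence.
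\end{proof}

\begin{remark}\label{rem:dixon}
The polygons in Step 3 do have finite orbits, because the folding at $v_j$ replaces $v_j$ by $-v_j$.
They are cycles in Dixon's flexible bipartite linkage of the first kind. So for even $n$ the
polynomial $R_n$ has to be divisible by $\sum(-1)^j\ell_j^2$.
\end{remark}

\subsection{Specialisation}
Let $V$ be the $7$-dimensional algebraic torus with coordinates $(a_1,\dots,a_4;z_1:\dots:z_4)$. It
parametrises complex chains of four edges. The twist $g_1$ is a birational map of $V$, and
$h_m=D_2\circ g_1^m$ is a rational function on $V$.

\begin{lemma}\label{lem:independentfunctions}
For $m\neq m'$ the functions $h_m$ and $h_{m'}$ are algebraically independent over
$\CC(a_1,\dots,a_4)$.
\end{lemma}
\begin{proof}
We may assume that $m'=0$. Suppose that there is a relation. For general fixed real lengths, the map
$(h_0,h_m)$ then sends the real chains into a plane algebraic curve. We have
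\[h_0=|b+z_4|^2,\qquad h_m=|b'+z_4|^2,\]
where $b=z_2+z_3$ and $b'=b\circ g_1^m$ are non-zero and do not depend on $z_4$. As $z_4$ turns,
$(h_0,h_m)$ traces an ellipse or a segment with center $(|b|^2+a_4,|b'|^2+a_4)$. The algebraic curve
has finitely many components. So on some non-empty open set of triples $(z_1,z_2,z_3)$, this ellipse,
or the line spanned by this segment, does not vary.

Since $|b|$ is not locally constant, we are in the second case. Let the line be $h_m=ch_0+e$. Then
$b'=cb$ and $(c^2-c)|b|^2$ is constant, whence $c=1$. So on this open set $g_1^m$ fixes $z_2+z_3$ and
therefore $z_1$. At each point it thus agrees with the identity or with $\sigma_2$. By analyticity it
is equal to one of them, which contradicts Lemma \ref{lem:infinite}.
\end{proof}

\begin{proposition}\label{prop:Y}
There is a proper Zariski closed subset $Y\subset V$ with the following property. At every
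$c\in V\setminus Y$ the formulas for $g_1,\dots,g_1^8$ are regular with values in $V$, and
$(a_2,a_3,a_4,h_m(c))$ is free for some $m\in\{1,\dots,8\}$.
\end{proposition}
\begin{proof}
On a dense open set $V'\subset V$ the formulas are regular and the eight maps $(a_2,a_3,a_4,h_m)$ are
dominant morphisms to $U$. Pulling back the family of cubics, we obtain elliptic schemes
$\mathcal E_1,\dots,\mathcal E_8$ over $V'$ with non-torsion sections $P_1,\dots,P_8$. By Lemma
\ref{lem:independentfunctions} any two of their $j$-invariants are algebraically independent. So
their geometric generic fibers are pairwise non-isogenous, and every abelian subvariety of the product
is a product of some of the factors. Hence the multiples of $(P_1,\dots,P_8)$ are Zariski dense. Since
$\dim V'=7<8$, Theorem \ref{thm:RMM} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For algebraically independent lengths the theorem follows from Propositions \ref{prop:criterion} and
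\ref{prop:independent}.

The real polygons $z$ with admissible side lengths form a Zariski open subset $\mathcal M$ of the real
vector space $\{z\in\CC^n\mid\sum z_j=0\}$. The group $\Gamma$ acts on $\mathcal M$ by regular maps.
Let $\mathcal Y\subset\mathcal M$ be the real algebraic set of polygons whose first four edges define
a point of $Y$. It is a proper subset, since $n\geq5$ and the real chains are Zariski dense in $V$.
The intersection
\[\mathcal Z=\bigcap_{\gamma\in\Gamma}\gamma\mathcal Y\]
is Zariski closed in $\mathcal M$ and invariant. So the set $L$ of length vectors of the polygons in
$\mathcal Z$ is semi-algebraic.

The length map is a submersion on $\mathcal M$ and $\mathcal Y$ is a null set. Hence for almost every
$\ell$ the lengths are algebraically independent and $\mathcal Y$ contains no component of $M_\ell$.
Such an $\ell$ does not lie in $L$, by statement (1) in the case already proved. Thus $L$ is a
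semi-algebraic null set, and so it is contained in a hypersurface.

Choose $R_n\neq0$ vanishing on $L$ and on all non-admissible vectors. If $R_n(\ell)\neq0$, then every
orbit in $M_\ell$ leaves $\mathcal Y$. By Proposition \ref{prop:Y} it meets $N_2$, and Proposition
\ref{prop:criterion} applies.
\end{proof}

\section{The K3 surface of pentagons}\label{sec:K3}
Let $n=5$ and $a\in(\CC^*)^5$. The foldings \eqref{eqn:fold} extend to automorphisms of $X_a$ because
a K3 surface is minimal. Unlike in the real case, there are now points at infinity and isotropic
diagonals. In the following two lemmas we assume that $a_1,\dots,a_5$ are algebraically independent.

\subsection{Leaving the boundary}
\begin{lemma}\label{lem:boundary}
Every $\Gamma$-orbit in $X_a$ meets $X_a^\circ$.
\end{lemma}
\begin{proof}
Through a given point choose a germ of a holomorphic arc which is not contained in an algebraic
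curve. Its coordinates $z_j$ are non-zero meromorphic germs, and \eqref{eqn:fold} applies to the arc
and to all of its images. If all the orders $\nu_j=\ord z_j$ are equal, then the center of the arc
lies in $X_a^\circ$. So it suffices to achieve this by foldings. We use two consequences of
\eqref{eqn:fold} for the folding of two adjacent edges $j$ and $k$.
\begin{enumerate}
\item[(i)] If $\nu_j<\nu_k$, then the two orders are exchanged, and the new $w_j$ has the same leading
term as the old $w_k$.
\item[(ii)] If $\nu_j=\nu_k<\ord(z_j+z_k)$, then both new edges have order $\ord(z_j+z_k)$. Indeed,
$w_j+w_k$ has the same leading term as $(a_j-a_k)/z_j$.
\end{enumerate}
The foldings commute with the symmetry $z\leftrightarrow w$, so (ii) has an analogue for the $w_j$. By
(i) we can rearrange the orders as we like. Since $\sum z_j=\sum w_j=0$, the minimal and the maximal
order are each attained at least twice.

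If there are three different orders, arrange that $\nu_1=\nu_2<\nu_3<\nu_4=\nu_5$. Then
$\ord(z_1+z_2)=\ord z_3$ and $\ord(w_4+w_5)=\ord w_3$. By (ii) and its analogue, $\sigma_1\sigma_4$
makes all orders equal.

If there are two different orders, we may assume by symmetry that $\nu_4=\nu_5<\nu_1=\nu_2=\nu_3$. Let
$c_1,c_2,c_3$ be the leading coefficients of $w_1,w_2,w_3$. As $z_4+z_5=-(z_1+z_2+z_3)$, it follows
from (ii) that $\sigma_4$ makes all orders equal unless
\[a_1/c_1+a_2/c_2+a_3/c_3=0.\]
By (i), applying $\sigma_3,\sigma_2,\sigma_1$ in turn shifts the three edges of maximal order by one
position and keeps $c_1,c_2,c_3$. We can repeat this shift. So we are done unless
$a_{1+m}/c_1+a_{2+m}/c_2+a_{3+m}/c_3=0$ for $m=0,1,2$. This is impossible, because the Hankel
determinant of $a_1,\dots,a_5$ is non-zero.
\end{proof}

\subsection{The five diagonals}
\begin{lemma}\label{lem:diagonals}
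At every point of $X_a^\circ$, some $D_j$ is transcendental over $\QQ(a_j,a_{j+1},a_{j+2})$.
\end{lemma}
\begin{proof}
Suppose not. The quadrilateral spanned by $z_1,z_2,z_3$ has squared sides $a_1,a_2,a_3,D_1$ and squared
diagonals
\[p=(z_1+z_2)(w_1+w_2)=D_3,\qquad q=(z_2+z_3)(w_2+w_3)=D_4.\]
Both $p$ and $q$ lie in $K=\overline{\QQ(a_1,a_3,a_4,a_5)}$. The Cayley--Menger relation of the
quadrilateral reads $\Phi(a_2,D_1)=0$, where
\begin{gather*}
\Phi(x,y)=xy(x+y)-(a_1+a_3+p+q)\,xy+\alpha x+\beta y+\kappa\ \in K[x,y],\\
\alpha=(a_1-q)(p-a_3),\qquad\beta=(a_1-p)(q-a_3),\qquad\kappa=(a_1a_3-pq)(a_1+a_3-p-q).
\end{gather*}
We claim that $p$ and $q$ lie in $k=\overline{\QQ(a_1,a_3)}$.

Since $D_1$ is algebraic over $k(a_2)$, the point $(a_2,D_1)$ lies on an irreducible plane curve defined
over $k$. As $a_2$ is transcendental over $K$, this curve is a component of $\Phi=0$. If $\Phi$ is
irreducible, then it follows that $\Phi\in k[x,y]$. So $p+q$ and $\alpha$ lie in $k$, and hence so do $p$
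and $q$. If $\Phi$ is reducible, then it has a factor $y-c$, $x-c$ or $x+y-c$.
\begin{itemize}
\item In the first case $c=\alpha=\kappa=0$, which gives $(p,q)=(a_3,a_1)$.
\item In the second case $c=\beta=\kappa=0$, which gives $(p,q)=(a_1,a_3)$.
\item In the third case $c=a_1+a_3+p+q$, $\alpha=\beta$ and $\beta c+\kappa=0$. Since
$\alpha-\beta=(a_1-a_3)(p-q)$, we have $p=q$. Then $\beta c+\kappa=p(a_1-a_3)^2$, so $p=q=0$.
\end{itemize}
This proves the claim.

Consequently $D_3\in k\cap\overline{\QQ(a_3,a_4,a_5)}=\overline{\QQ(a_3)}$, and likewise
$D_4\in\overline{\QQ(a_1)}$. By cyclic symmetry every $D_j$ lies in
$\overline{\QQ(a_j)}\cap\overline{\QQ(a_{j+2})}=\overline\QQ$. Then $\Phi(a_2,D_1)=0$ is a polynomial
relation over $\overline\QQ$ between $a_1,a_2,a_3$ in which $a_1^2a_3$ has coefficient one. This is a
contradiction.
\end{proof}

\subsection{Absence of finite orbits}
\begin{proof}[Proof of Theorem \ref{thm:K3}]
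Spreading out from the generic parameter, we obtain a dense open set $B\subset(\CC^*)^5$ and a smooth
projective family $\mathcal X\to B$ with fibers $X_a$, on which $\Gamma$ acts fiberwise. The surfaces
$X_a^\circ$ form an open subset $\mathcal X^\circ\subset\mathcal X$.

Let $a\in B$ and $z\in X_a^\circ$, and suppose that $(a_j,a_{j+1},a_{j+2},D_j(z))$ is free. The points
of $X_a^\circ$ with the same ratio $z_{j+3}:z_{j+4}$ as $z$ form a curve $C$. The projection to
$(z_j:z_{j+1}:z_{j+2})$ identifies $C$ with an open subset of the corresponding cubic, and $g_j$ acts as
the translation by $P$. So the $g_j$-orbit of $z$ is infinite and its Zariski closure contains $C$.

Now let the $a_j$ be algebraically independent. By Lemmas \ref{lem:boundary} and \ref{lem:diagonals} and
by \eqref{eqn:algebraic}, the Zariski closure of every orbit contains such a curve $C$. The function
$D_{j+2}=(z_j+z_{j+1})(w_j+w_{j+1})$ is not constant on $C$, because $z_j/z_{j+1}$ is not. So it takes
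infinitely many values outside $\Sigma_{j+2}$ on $C$. The orbit closure therefore contains infinitely many
curves and is equal to $X_a$.

Finally, let $\mathcal Y\subset\mathcal X$ be the union of $\mathcal X\setminus\mathcal X^\circ$ and of the
preimage of $Y$ under the dominant morphism $\mathcal X^\circ\to V$. This is a proper closed subset. By
Proposition \ref{prop:Y} and the second paragraph, every finite orbit lies in the closed invariant set
$\mathcal Z=\bigcap_{\gamma\in\Gamma}\gamma\mathcal Y$. For very general $a$ the fiber $\mathcal Z_a$ is a
proper closed invariant subset of $X_a$, hence empty. So the image of $\mathcal Z$ is a proper closed subset
of $B$, and its complement is the required open set.
\end{proof}

\end{document}
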